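\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcounter{para}[section]
\newcommand{\para}{\medskip\stepcounter{para}\noindent{\bf\arabic{para}.}\ }
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Oi}{O(\mu^\infty)}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf Arnold diffusion for trigonometric polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the a priori stable Hamiltonian $\frac12p\cdot Ap+\eps V(q)$ with $n\geq5$ degrees of freedom, where $V$ is a fixed trigonometric polynomial. Under finitely many explicit algebraic conditions on $(A,V)$, we prove that for every small $\eps>0$ there are orbits whose actions drift by a quantity independent of $\eps$, in time at most $\exp(C/\sqrt\eps)$. For any spanning spectrum whose convex hull has primitive vertices, the conditions hold outside a proper algebraic set of parameters.
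\end{abstract}

\section{Introduction}

The subject of this paper is the instability of the action variables for
\begin{equation}\label{ham}
H_\eps(q,p)=\tfrac12\,p\cdot Ap+\eps V(q),\qquad (q,p)\in\T^n\times\R^n,
\end{equation}
where $\T=\R/2\pi\Z$, $A$ is positive definite and $V$ is a trigonometric polynomial. By Nekhoroshev's theorem \cite{Nek77}, the actions are nearly constant during a time $\exp(c\eps^{-a})$. The exponent $a=1/(2n)$ is due to Lochak and Neishtadt \cite{LN92} and to P\"oschel \cite{Pos93}. Bounemoura and Marco \cite{BM11} observed that a drifting orbit must meet simple resonances, and obtained $a=1/(2(n-1))$ for a drift of order one. J.~Zhang and K.~Zhang \cite{ZZ17} then reached any $a<1/(2(n-2))$. This matches the examples of \cite{Bes96,Zha11}, see also \cite{MS02,LM05}.

So the time-scale at which stability breaks down is known for the worst perturbation. It is another matter to show that stability breaks down at all for a given one. In Arnold's example \cite{Arn64} and its descendants, the perturbation is designed to preserve a family of hyperbolic tori, and a second, much smaller, parameter splits their invariant manifolds. The genericity theorems, in smooth classes \cite{BKZ16,KZ20,CX23} and recently in the analytic class \cite{Gul26}, modify the perturbation in an infinite-dimensional space. They give no information on a prescribed finite-dimensional family, as is pointed out in \cite[Section 1.6]{Gul26}. Verifiable criteria are known for a priori unstable systems \cite{DLS06,DLS16,DS17}, where the hyperbolicity does not depend on $\eps$, and for special systems with several time-scales \cite{Pro03}.

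Our goal is to prove Arnold diffusion for \eqref{ham} itself, with $A$ and $V$ fixed and for all small $\eps$. The hypotheses are finitely many polynomial inequalities on $A$ and on the coefficients of $V$ (Theorem~\ref{main}), and they are generic in the algebraic sense (Theorem~\ref{generic}). They hold for instance for
\begin{equation}\label{example}
H_\eps=n^2\sum_{j}p_j^2+\sum_{i<j}(i+j)\,p_ip_j+\eps\sum_{j}\cos q_j,\qquad n\geq5 .
\end{equation}
The cases $n=3$ and $n=4$ are not covered, and we do not claim that our bound on the diffusion time is optimal.

Several tools are borrowed. The use of extremal harmonics goes back to Kozlov and Treshchev \cite{KT89}. Reading an exponentially small splitting at a complex singularity of the separatrix is Lazutkin's idea, see \cite{Gel99,BFGS12}. Our transitions are scattering maps in the spirit of \cite{DLS06}, and we link them by a holomorphic variant of the windows of Easton and Marco \cite{Mar96}. The polytopes of Section~\ref{sdrift} are akin to Craciun's zero-separating surfaces \cite{Cra15}.

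\section{Main results}

\para Let $n\geq5$ and let $V=\sum_{k\in S}V_ke^{ik\cdot q}$ be real, where $S=-S$ is a finite subset of $\Z^n\setminus\{0\}$ which spans $\R^n$, and $V_k\neq0$ for $k\in S$. The elements of $S$ are called harmonics. We set $\sca k{k'}=k\cdot Ak'$. Lengths and orthogonality in $\R^n$ refer to this scalar product.

Given $k_0\in S$ and a three-dimensional rational subspace $\Lambda\ni k_0$, we put
\[ a(k)=\frac{\sca k{k_0}}{\sca{k_0}{k_0}},\qquad
W_k(p)=\sum_{\substack{k',k''\in S\\ k'+k''=k}}V_{k'}V_{k''}\frac{\sca{k'}{k''}}{\sca{k'}p^2}\quad(k\in\Lambda\setminus\R k_0). \]
We say that $(A,V)$ is \emph{non-degenerate} if $k_0$ and $\Lambda$ can be chosen so that the following hold.
\begin{itemize}
\item[(H1)] The vector $k_0$ is primitive and of maximal length in $S$. The numbers $a(k)$, $k\in S$, are distinct.
\item[(H2)] No harmonic other than $\pm k_0$ lies in $\Lambda$ or is orthogonal to $\Lambda\cap k_0^\perp$.
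\item[(H3)] Let $S_2$ be the set of those $k\in\Lambda\setminus\R k_0$ for which $W_k$ is not identically zero on $\Lambda^\perp$. Then $S_2\cup\{k_0\}$ spans $\Lambda$, and $2a(k)\notin\Z$ for $k\in S_2$.
\end{itemize}

\para Here is our main statement.

\begin{theorem}\label{main}
Let $(A,V)$ be non-degenerate. There are a non-empty open subset $U$ of the $(n-4)$-dimensional ellipsoid $\{p\in\Lambda^\perp\mid\sca pp=1\}$ and constants $C,\eps_0>0$ with the following property. For every $0<\eps\leq\eps_0$ and every $1$-Lipschitz path $\gamma:[0,1]\to U$, there are a solution of \eqref{ham}, a time
\[ \tau\leq\exp(C/\sqrt\eps) \]
and a non-decreasing surjection $\sigma:[0,\tau]\to[0,1]$ such that
\[ |p(t)-\gamma(\sigma(t))|\leq C\sqrt\eps,\qquad 0\leq t\leq\tau . \]
In particular, for each such $\eps$ there is a solution with $|p(\tau)-p(0)|\geq c$, where $c>0$ is independent of $\eps$.
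\end{theorem}

\begin{theorem}\label{generic}
Fix $S$, and assume that the vertices of its convex hull are primitive. Then the conclusion of Theorem~\ref{main} holds for all $(A,(V_k)_{k\in S})$ outside a proper real algebraic subset.
\end{theorem}

\begin{proof}[Proof, assuming Theorem~\ref{main}]
A longest harmonic is a vertex. So it is enough to find, for each vertex $k_0$, a space $\Lambda$ for which the conditions other than maximality hold outside a proper algebraic set. Note that $S\cap\R k_0=\{\pm k_0\}$.

A finite symmetric set which spans a space of dimension at least two contains two vectors whose sum is not parallel to any of its non-zero elements: take two adjacent directions in a plane spanned by elements of the set. We apply this to $S$ modulo $k_0$, and get a sum $m_1=k'+k''$. We apply it again to $S$ modulo $k_0$ and $m_1$, and get a sum $m_2$. The span $\Lambda$ of $k_0,m_1,m_2$ meets $S$ only at $\pm k_0$.

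Fix $\omega\in\R^n$ with $k\cdot\omega=0$ on $\Lambda$ and $k\cdot\omega\neq0$ on $S\setminus\Lambda$. Then $W_{m_1}(A^{-1}\omega)$ is a polynomial in $(A,V)$, in which $V_{k'}V_{k''}$ has the coefficient $2\sca{k'}{k''}/(k'\cdot\omega)^2$. So it is not identically zero, and the same is true for $m_2$. Since $|a(k)|\leq2$ on $S+S$ when $k_0$ is longest, the remaining conditions exclude finitely many non-trivial linear or quadratic relations among the entries of $A$.
\end{proof}

For \eqref{example}, the matrix $A$ is diagonally dominant. We take $k_0=e_1$, and $\Lambda$ spanned by $e_1$, $e_2+e_3$, $e_4+e_5$. Then $a(e_j)=(1+j)/(2n^2)$ for $j\geq2$, and $S_2=\{\pm(e_2+e_3),\pm(e_4+e_5)\}$. Each $e_j$, $j\geq2$, has a positive product with $e_2+e_3-a(e_2+e_3)e_1$. So (H1)--(H3) hold.

\para Let us describe the proof. Near $\Lambda^\perp$ the system consists of a pendulum, two slow rotators and $d=n-3$ fast ones. The splitting is of polynomial size in the slow directions. One slow rotator provides transverse homoclinic orbits, and the other allows us to jump over all resonances of high order (Section~\ref{sslow}).

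In the fast directions the splitting may be dominated by harmonics of very high order, which we cannot compute. But we can compute $d$ subdominant ones at the singularity of the separatrix (Section~\ref{ssing}). Using orbits which follow the separatrix twice, we deduce that no linear combination of the fast actions is conserved by all transitions (Section~\ref{ssplit}). This is enough to decrease a suitable polyhedral distance to any target (Section~\ref{sdrift}).

Throughout, $|\cdot|$ is the supremum norm, except for integer vectors where it is the $\ell^1$ norm.

\section{The averaged system}\label{sslow}

\para We set $\mu=\sqrt\eps$ and divide the actions by $\mu$. From now on $H=\frac12\sca pp+V$, and the original actions are $\mu p$. After constant rescalings and a translation, $\sca{k_0}{k_0}=1$ and $V_{k_0}=1/2$. By scaling, the radius of the ellipsoid in Theorem~\ref{main} is irrelevant.

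Complete $k_0$ to a basis $k_0,k^1,\dots,k^{n-1}$ of $\Z^n$ such that $k_0,k^1,k^2$ span $\Lambda$. Let $x=k_0\cdot q$ and $\psi_i=(k^i-a(k^i)k_0)\cdot q$, with conjugate actions $y,J$. We work on the covering $(x,\psi)\in\R\times\T^{n-1}$, whose deck transformation has the form $(x,\psi)\mapsto(x+2\pi,\psi+\beta)$. There
\[ H=\tfrac12y^2+\cos x+\tfrac12J\cdot BJ+V_1,\qquad V_1=\sum_{k\neq\pm k_0}V_k\,w^{2a(k)}e^{il(k)\cdot\psi}, \]
where $w=e^{ix/2}$, $w^{2a}$ stands for $e^{iax}$, $B$ is positive definite and $l(k)\in\Z^{n-1}$. By (H1),
\[ \bar a=\max_{k\in S\setminus\{\pm k_0\}}|a(k)|<1 . \]
The separatrix of the pendulum from $x=0$ to $x=2\pi$, with $x(0)=\pi$, is given by
\[ w_0(t)=-\tanh\big((t-i\pi/2)/2\big). \]

We write $\psi=(\theta,\ph)\in\T^2\times\T^d$ and $J=(P,I)$. The indices $s$ and $f$ denote slow and fast blocks. With $\nu=(BJ)_s$ we have
\[ \tfrac12J\cdot BJ=\tfrac12\nu\cdot B_s^{-1}\nu+h(I), \]
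where $h$ is a positive definite quadratic form, and $\Lambda^\perp=\{y=0,\ \nu=0\}$. Setting $\omega=\mu\nabla h(I)$, we get
\begin{equation}\label{freq}
l\cdot BJ=\mu^{-1}l_f\cdot\omega+\tilde l\cdot\nu,\qquad\tilde l=B_s^{-1}(Bl)_s .
\end{equation}
Condition (H2) says that $l_f\neq0$ and $\tilde l\neq0$ for $l=l(k)$, $k\in S\setminus\{\pm k_0\}$.

\para We now choose the place where the drift occurs. For $i=1,\dots,d$, let $k_i$ minimize $a(k)$ among the harmonics such that $l_f(k)$ is not in the span of $l_f(k_1),\dots,l_f(k_{i-1})$. By (H1) and the symmetry of $S$, $a(k_i)<0$. Let $\omega^*\in\R^d$, and let $p^*\in\Lambda^\perp$ be the point where $\nabla h=\omega^*$. We require
\begin{equation}\label{cone}
l_f(k_i)\cdot\omega^*>0\quad(1\leq i\leq d),\qquad W_k(p^*)\neq0\quad(k\in S_2).
\end{equation}
For $\nu^*\in\R^2$ such that $l_s(k)\cdot\nu^*\neq0$ on $S_2$, we define the Melnikov potential
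\[ D(\theta)=\frac12\sum_{k\in S_2}W_k(p^*)\,e^{il_s(k)\cdot\theta}\int_\R w_0(t)^{2a(k)}e^{i(l_s(k)\cdot\nu^*)t}\,dt, \]
the integrals being taken in the sense of Abel.

\begin{lemma}\label{melnikov}
There is a non-empty open set of pairs $(\omega^*,\nu^*)$ satisfying \eqref{cone} for which one can find $\eta\in\R^2$ independent of $\nu^*$ and two analytic arcs $\theta_i(b)=\theta_i+b\eta+s_i(b)\nu^*$, $s_i(0)=0$, $i=1,2$, with the following properties. Along them $\nu^*\cdot\nabla D=0$ and $(\nu^*\cdot\nabla)^2D\neq0$. Moreover, with $D_i(b)=D(\theta_i(b))$,
\[ D_i'(0)=0,\qquad D_i''(0)<0,\qquad s_1'(0)\neq s_2'(0). \]
\end{lemma}

\begin{proof}
If $2a\notin\Z$, moving the contour around $i\pi/2$ and using Hankel's formula gives
\[ \Big|\int w_0^{2a}e^{i\lambda t}dt\Big|\sim c_a\lambda^{-2a-1}e^{-\pi\lambda/2}\quad(\lambda\to+\infty),\qquad c_a>0 . \]
Elements of $S_2$ with the same $l_s$ have different values of $a$, so their contributions do not cancel for large $\nu^*$. Let $\nu^*$ tend to infinity along an irrational ray. Among the vectors $l_s(k)$, $k\in S_2$, let $l'$ minimize $|l'\cdot\nu^*|$, and let $l''$ do the same among those independent of $l'$. It exists by (H3). With $\vartheta'=l'\cdot\theta+\mathrm{const}$ and $\vartheta''=l''\cdot\theta+\mathrm{const}$,
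\[ D=A'\big(\cos\vartheta'+f_1(\vartheta')\big)+A''\big(\cos\vartheta''+f_2(\vartheta',\vartheta'')\big), \]
where $A',A''>0$, $A''/A'\to0$, and $f_1,f_2\to0$ in $C^2$. Take $\eta=\partial/\partial\vartheta''$, and let $\theta_1,\theta_2$ be the critical points close to $(\vartheta',\vartheta'')=(0,0)$ and $(\pi,0)$. Then $D_i''(0)\sim-A''$. Finally
\[ s_i'(0)=-\frac{\eta\cdot\nabla^2D(\theta_i)\nu^*}{\nu^*\cdot\nabla^2D(\theta_i)\nu^*} \]
is non-zero, with opposite signs for $i=1,2$. These properties are open.
\end{proof}

We fix $(\omega^*,\nu^*)$ in this open set, each of the two vectors having rationally independent components. We also avoid the zeros of one rational function, which depends only on $(A,V,k_0,\Lambda)$ and appears in Lemma~\ref{twist}.

\para If Theorem~\ref{main} failed for every neighbourhood $U$ of $p^*$ and all $C,\eps_0$, there would be sequences $\mu_j\to0$, $\delta_j\to0$, and paths $\gamma_j$ within $\delta_j$ of $p^*$, for which the conclusion fails with $C=j$. \emph{So it is enough to work along an arbitrary such sequence, and to construct the orbits for large $j$ with constants independent of $j$.} We omit the index $j$. We set $L=\log(1/\mu)$, and we may assume $\delta\geq1/L$.

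The symbols $\lesssim$, $\asymp$, $O$, $o$ and the constants $C$ refer to this sequence, and are uniform in all other variables. A quantity is \emph{polynomial} if it is a fixed power of $\mu$. It is $\Oi$ if it is $O(\mu^M)$ for every $M$, and it is \emph{negligible} if it is $O(\exp(-\mu^{-2}/C))$. We fix a large constant $C_0$. The real actions $J$ will stay in
\[ \mathcal N=\{|\omega-\omega^*|\lesssim\delta,\ |\nu-\nu^*|\leq\delta\}. \]
A normal form of any fixed order involves finitely many divisors. These do not vanish at $(\omega^*,\nu^*)$, so the normal form is defined for large $j$. \emph{We always let the order tend to infinity sufficiently slowly along the sequence}, which makes the remainder $\Oi$.

\para Let $c=(1-\bar a)/4$. Fix $\kappa>0$ very small compared with $c$ and with the differences of the numbers $a(k)$, $k\in S$. Put $T=\mu^{1-\kappa}$ and consider the complex domain
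\[ \mathcal D=\{|\mu p-p^*|\leq C_0\delta,\ T/10\leq|w|\leq10,\ |\Im\theta|\leq2C_0,\ |\Im\ph|\leq2\kappa L\}. \]

\begin{lemma}\label{average}
There is an exact symplectic real-analytic map $\Psi$ on $\mathcal D$, which moves $(q,\mu p)$ by $O(\mu^{4c})$, such that $H\circ\Psi=\bar H+\Oi$, where
\[ \bar H=\tfrac12y^2+\cos x+\tfrac12J\cdot BJ+Z,\qquad Z=Z_2+Z_3+\cdots . \]
Each $Z_j$ is a trigonometric polynomial in $q$ independent of $\ph$, whose coefficients are rational and homogeneous of degree $2-2j$ in $p$. One has
\begin{equation}\label{Z2}
Z_2=-\frac12\sum_{\substack{k',k''\in S\setminus\Lambda\\k'+k''\in\Lambda}}V_{k'}V_{k''}\frac{\sca{k'}{k''}}{\sca{k'}p^2}\,e^{i(k'+k'')\cdot q},
\end{equation}
\begin{equation}\label{Zbound}
|Z|+|\partial_qZ|+\mu^{-1}|\partial_pZ|\lesssim\mu^2|w|^{-4\bar a}.
\end{equation}
\end{lemma}

\begin{proof}
We remove the Fourier modes outside $\Lambda$ by Lie transforms, order by order in $V$, with $\frac12\sca pp$ as unperturbed part. A term of order $j$ is a product of $j$ factors $V_ke^{ik\cdot q}$ and of a homogeneous rational function, regular at $p^*$. Its degree is $2-2j$ in the Hamiltonian and $1-2j$ in the generator. The second order gives \eqref{Z2}.

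On $\mathcal D$, $\mu^2|e^{ik\cdot q}|$ is $O(\mu^{2\kappa})$ for $k=\pm k_0$ and $O(\mu^{8c-C\kappa})$ for the other harmonics. So each order gains a factor $\mu^{2\kappa}$. Each term of the generator has at least one factor with $k\neq\pm k_0$, and each term of $Z$ has at least two. This gives the estimates, since $Z$ may be evaluated at real $\ph$.
\end{proof}

\para Near the saddle, the pendulum energy $e=\frac12y^2+\cos x-1$ equals $N+O(N^2)$, a function of $N=uv$ in Moser's analytic coordinates \cite{Mos56}. Our separatrix leaves along $u>0$, and reaches the next saddle along $v>0$. We expand $Z$ in powers of $\mu$ by means of \eqref{freq}, and normalize $\bar H$ order by order. The coefficients are trigonometric polynomials in $\theta$, and the divisors are $il_s\cdot\nu+je'(N)$ with $(l_s,j)\neq0$. We obtain the \emph{Birkhoff chart} $(\psi,J,u,v)$, defined for $u,v$ in a fixed disc and $|\Im\psi|\leq C_0$. It is exact symplectic and $O(\mu^2)$-close to the previous chart, it leaves $I$ unchanged, and in it
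\[ \bar H=g_0(J,N)+\Oi,\qquad g_0=1+\tfrac12J\cdot BJ+e(N)+O(\mu^2). \]
We carry it to the other saddles by the deck transformation. A \emph{slow curve} is a curve in $\mathcal N$ on which $I$ and $g_0(J,0)$ are constant. The next lemma says that resonances occupy a small part of every slow curve.

\begin{lemma}\label{twist}
For $l\in\Z^{n-1}\setminus\{0\}$ and $0<\varrho<1$, the part of a slow curve where $|l\cdot\partial_Jg_0(J,0)|\leq\varrho$ has length at most $\mu^{-C}\varrho^{1/n}$.
\end{lemma}

\begin{proof}
We use the coordinates $(\nu,I)$ and write $g_0$ for $g_0(\cdot,0)$. Slow curves are orbits of $X=\partial_{\nu_2}g_0\,\partial_{\nu_1}-\partial_{\nu_1}g_0\,\partial_{\nu_2}$. The Wronskian along $X$ of the $n-1$ first derivatives of $g_0$ has an expansion in powers of $\mu$, whose coefficients are rational in $(\omega,\nu)$. We claim that this formal series is not zero. We then require its first non-zero coefficient not to vanish at $(\omega^*,\nu^*)$. It follows that $f=l\cdot\partial_Jg_0/|l|$ satisfies $\max_{i\leq n-2}|X^if|\geq\mu^C$, while its derivatives of order at most $n-1$ are polynomially bounded. The lemma is then the usual sublevel estimate \cite{Pya69}.

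To prove the claim, give the weight $j-i$ to the product of $\mu^j$ and a rational function of degree $i$ in $\nu$. The terms of $Z_2$ have weight at least $2$, and those of $Z_j$, $j\geq3$, at least $4$. Derivatives and divisions by the divisors do not lower the weight, and $\partial_J$ raises it by one. So, up to terms of weight at least $4$, $g_0$ is the sum of $1+\frac12J\cdot BJ$ and of the $\theta$-average of $Z_2$ at $x=y=0$. This average is
\[ \bar Z=\sum_l\frac{c_l}{(l\cdot BJ)^2},\qquad c_l=\tfrac12\sca{U_l}{\overline{U_l}},\quad U_l=\sum_{l(k)=l}V_kk, \]
where $l$ runs through the non-zero values of $l(k)$ on $S$. As $\bar a<1$, the sum $U_l$ has one term or two independent terms, so $c_l>0$.

Up to a non-zero factor, the part of lowest weight of the Wronskian is therefore the Wronskian, along the ellipses $\nu\cdot B_s^{-1}\nu=\mathrm{const}$, of the functions $1,\nu_1,\nu_2$ and
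\[ \xi\cdot\partial_I\bar Z=-2\sum_lc_l\frac{l_f\cdot\nabla^2h\,\xi}{(l\cdot BJ)^3}, \]
where $\xi$ runs through a basis of $\{\xi\cdot\omega=0\}$. We must see that these functions are linearly independent. By \eqref{freq} and (H2), for generic $\omega$ the equations $l\cdot BJ=0$ define lines in the $\nu$-plane, which are distinct for non-parallel vectors $l$. On a generic complexified ellipse they produce distinct poles. Parallel vectors $l$ contribute with the same sign. So if $\xi\cdot\partial_I\bar Z$ is affine on the ellipse, then $l_f(k)\cdot\nabla^2h\,\xi=0$ for all $k\in S$, and $\xi=0$.
\end{proof}

\para Fix $m_0$ so large that, by Lemma~\ref{twist}, the inequalities
\begin{equation}\label{good}
|l\cdot\partial_Jg_0(J,0)|\geq\mu^{m_0},\qquad 0<|l|\leq\mu^{-3},
\end{equation}
hold with a factor $2$ to spare on each slow curve, outside a set of length $\mu^4$. A point of $\mathcal N$ which satisfies \eqref{good} is called \emph{good}. We set $r=\mu^{m_0+5}$.

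We now construct homoclinic orbits of $\bar H$ which follow the separatrix twice. Fix $J\in\mathcal N$. Let $t_1=O(L)$ be the time needed by the pendulum to go from $(u,v)=(r/4,0)$ to $x=\pi$. Consider the initial points
\[ z(b,s,\ph):\qquad\theta=\theta_1+b\eta+(s-t_1)\nu,\quad u=r/4,\quad v=0, \]
with actions $J$ and fast angles $\ph$. Let $b_*$ be a small constant. The times $t$ such that
\[ \theta_1+t\nu-\beta_s\equiv\theta_2+b_t\eta\pmod{2\pi\Z^2},\qquad|b_t|\leq b_*^2, \]
have bounded gaps, because $\nu^*$ is irrational. Let $\mathcal T$ be a set of $\asymp L$ such times in $[3L,4L]$, whose mutual distances exceed a large constant.

\begin{lemma}\label{twobump}
For $t\in\mathcal T$ there is a real-analytic function $s_t(b)=s_1(b)+o(1)$ on the complex disc $|b|\leq2b_*$ such that the $\bar H$-orbit of $z(b,s_t(b),\ph)$ follows the separatrix twice and enters the chart at $x=4\pi$ with $N=0$. The derivative in $s$ of this final value of $N$ has modulus at least $\mu^2$. Moreover:
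\begin{itemize}
\item[(i)] The orbit crosses $x=3\pi$ at time $t_1+t_2(b)$, where $t_2=t+O(1)$ and $|t_2'|\asymp1$.
\item[(ii)] For real $b$, the final action $J_t(b)=(P_t(b),I)$ lies within $\Oi$ of the slow curve of $J$, and $|J_t'|\asymp\mu^2$. If $\pm b\in[b_*/2,b_*]$, then $\mp\eta\cdot(P_t(b)-P)\asymp\mu^2$.
\item[(iii)] For real $b$ and $t\neq t'$, one has $\mu^2\lesssim|s_t(b)-s_{t'}(b)|\lesssim\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider an orbit which leaves a Birkhoff chart with $N=O(\mu^2)$ and crosses $x=\pi$ with slow phase $\theta$. By \eqref{Z2}, first order perturbation theory and the conservation of $\bar H$, it enters the next chart with
\[ P^+=P+\mu^2\nabla D(\theta)+o(\mu^2),\qquad N^+=N-\mu^2\nu^*\cdot\nabla D(\theta)+o(\mu^2). \]
These formulas are uniform for $\theta$, $N/\mu^2$ and the variation of $P/\mu^2$ in fixed complex domains, so they can be differentiated.

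The value $N_1$ of $N$ after the first excursion thus satisfies $|\partial_sN_1|\asymp\mu^2$ near $s_1(b)$. For bounded complex $\sigma$, the equation $N_1=e^{-t-\sigma}$ determines $s=s_1(b)+o(1)$. The time between the two crossings is then $t_2=t+\sigma+\mathrm{const}+o(1)$. The phase at the second crossing, brought back by the deck transformation, is
\[ \theta_2+(b+b_t)\eta+(s+t_2-t)\nu^*+o(1). \]
So the final value of $N/\mu^2$ has a uniformly simple zero in $\sigma$, at which
\begin{gather*}
t_2=t+s_2(b+b_t)-s_1(b)+o(1),\\
\eta\cdot(P_t-P)=\mu^2\big(D_1'(b)+D_2'(b+b_t)+o(1)\big).
\end{gather*}
With Lemma~\ref{melnikov} this gives (i) and (ii). The bound on the derivative in $s$, and (iii), follow from $|N_1|\asymp e^{-t}\in[\mu^4,\mu^3]$ and $|\partial_sN_1|\asymp\mu^2$.
\end{proof}

\section{The singularity of the separatrix}\label{ssing}

In this section we fix $J^0\in\mathcal N$ and a real vector $\Omega=(BJ^0)_f+O(1)$, so that $\mu\Omega\to\omega^*$. We denote by $R_\alpha$ the translation $\ph\mapsto\ph+\alpha$, and by $G^t$ the flow of $\bar H-\Omega\cdot I$. These commute. The fast rotation has been removed from $G^t$, so it can be used for complex $t$. We denote by $\Phi^t$ the flow of $H$ conjugated by $\Psi$. It is defined as soon as the two ends of the orbit lie in the range of $\Psi$.

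\para We say that a point is \emph{$\varrho$-close to the separatrix at time $t$} if
\[ |w-w_0(t)|\leq\varrho\mu,\qquad|e|\leq\varrho\mu^{-2},\qquad|J-J^0|\leq\varrho\mu^{-1}. \]
Along the flow $G$ one has
\begin{equation}\label{ode}
\begin{gathered}
\dot w=-\tfrac12\sqrt{(1-w^2)^2-2ew^2}+\tfrac i2w\,\partial_yZ,\\
\dot e=-y\,\partial_xZ-\sin x\,\partial_yZ,\qquad\dot J=-\partial_\psi Z .
\end{gathered}
\end{equation}
The same equations hold for $H$, with $V_1$ in place of $Z$. The first one is regular at $w=0$.

Suppose that a $G$-orbit satisfies $|w-w_0(0)|+|e|+|J-J^0|\lesssim\mu^2L$ at $t=0$. Then it extends to
\[ |\Re t|\leq C,\qquad-1/2\leq\Im t\leq\pi/2,\qquad\lambda:=|t-i\pi/2|\geq T/2, \]
and is $\mu^{3c}$-close to the separatrix there. Indeed, let us integrate \eqref{ode} along paths on which $\lambda$ decreases. As long as $|w|\asymp\lambda$ and $|y|\lesssim1/\lambda$, the estimate \eqref{Zbound} gives
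\begin{gather*}
|e|\lesssim\mu^2L\lambda^{-4\bar a},\qquad|J-J^0|\lesssim\mu^2L(1+\lambda^{1-4\bar a}),\\
|w-w_0|\lesssim\mu^2L^2(1+\lambda^{3-4\bar a}),
\end{gather*}
and the angles differ from a linear motion by $o(1)$. As $\lambda\geq\mu$, these bounds close the bootstrap. For larger $|\Re t|$ the orbit is continued in the Birkhoff charts.

The corresponding flow maps are holomorphic and polynomially bounded on neighbourhoods of polynomial radius. So they are polynomially Lipschitz, and so are their inverses since they are symplectic. The same is true of a passage of duration $O(L)$ near a saddle. In particular, along such orbits and for real $t$,
\begin{equation}\label{compare}
\Phi^t=R_{t\Omega}G^t+\Oi .
\end{equation}

\para We now measure the failure of \eqref{compare} for orbits which come closer to the singularity. Let $t_*=i(\pi/2-T)$. Let $\mathcal U$ be the set of points which are $\mu^{2c}$-close to the separatrix at time $t_*$, with $|\Im\theta|\leq C_0$ and $|\Im\ph|\leq\kappa L$. For $|\Re\zeta|\leq T/4$ and $-T/4\leq\Im\zeta\leq T-\mu/2$, we define on $\mathcal U$ the \emph{kick}
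\[ K_\zeta=G^{-\zeta-T}\,R_{-T\Omega}\,\Phi^{2T}\,R_{-T\Omega}\,G^{\zeta-T}. \]
The time goes around a triangle. The two sides used by $G$ stay at distance at least $T/2$ from $i\pi/2$, and the horizontal side at distance at least $\mu/2$.

On the horizontal side $|V_1|+|\partial_qV_1|\lesssim\mu^{-2+8c-C\kappa}$. So $\mu^2e$ and $\mu J$ vary by $O(\mu^{8c-C\kappa})$ around the triangle, apart from the effect $O(\mu^{4c-C\kappa})$ of $\Psi^{\pm1}$. By \eqref{ode}, the error on $w$ is $O(\mu^{1+2c}+T^3\max|e|)$. Hence the whole path is $\mu^c$-close to the separatrix, and the angles follow their linear motion up to $O(\mu^c)$. Thus $K_\zeta$ is well defined, and holomorphic in all variables. We write its displacement in the coordinates $(w,e,\psi,J)$ as
\[ K_\zeta-\id=\sum_{l\in\Z^d}\Delta_l(\zeta)e^{il\cdot\ph},\qquad|\Delta_l|\lesssim\mu^{\kappa|l|-2}, \]
where the coefficients also depend on $(w,e,\theta,J)$.

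\begin{lemma}\label{kick}
For every $C_1$ there is $C_2$ such that the following hold on a slightly smaller domain $\mathcal U$, with $|\Im\ph|\leq\kappa L/2$.
\begin{itemize}
\item[(i)] If $\zeta\in i[0,T-C_2\mu L]$, then $\sum_l|\Delta_l(\zeta)|\mu^{-\kappa|l|/2}\leq\mu^{C_1}$.
\item[(ii)] Let $\zeta_0=i(T-2C_2\mu L)$ and
\[ K=\id+\sum_{l\cdot\omega^*>0}\Delta_l(\zeta_0)e^{il\cdot\ph}. \]
Then $K_{\zeta_0}=K+\Oi$.
\item[(iii)] There is $C$ such that, for every unit vector $\xi\in\R^d$ and every $z\in\mathcal U$ with $|\Im\ph|\leq C_0$,
\[ \max_{\alpha\in\T^d}|\xi\cdot(K-\id)_I(R_\alpha z)|\geq\mu^C . \]
\end{itemize}
\end{lemma}

\begin{proof}
The flow $\Phi$ commutes with itself. Applying \eqref{compare} at both ends of the horizontal side, we get $K_{\zeta+t}=R_{t\Omega}K_\zeta R_{-t\Omega}+\Oi$ for real $t$. By holomorphy, $\partial_\zeta\Delta_l=-i(l\cdot\Omega)\Delta_l+\Oi$. Therefore, for $\sigma,\sigma'\in[0,T-\mu]$,
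\begin{equation}\label{decay}
\Delta_l(i\sigma)=e^{(\sigma-\sigma')l\cdot\Omega}\Delta_l(i\sigma')+\Oi\qquad\text{if }(\sigma-\sigma')\,l\cdot\Omega\leq0 .
\end{equation}
For $\zeta=0$ the orbit stays in $\mathcal D$, so $\Delta_l(0)=\Oi$. By \eqref{decay}, each fixed mode with $l\cdot\omega^*\leq0$ is $\Oi$ for all $\sigma$. Each fixed mode with $l\cdot\omega^*>0$ is $O(\mu^{C_2l\cdot\omega^*/2-2})$ for $\sigma\leq T-C_2\mu L$. Only finitely many modes matter at a given polynomial accuracy, so (i) and (ii) follow.

For (iii), let $(\xi_i)$ be the basis dual to $(l_f(k_i))$, and let $a_i=a(k_i)\in(-1,0)$. We compute the change of $\xi_i\cdot I$ for $\zeta=i(T-\mu)$. The flow $G$ preserves $I$. Along the flow of $H$,
\[ \frac d{dt}\,\xi_i\cdot I=-i\sum_k(\xi_i\cdot l_f(k))\,V_k\,w^{2a(k)}e^{il(k)\cdot\psi}. \]
By the choice of $k_i$ and (H1), every non-zero term with $k\neq k_i$ has $a(k)>a_i$. The horizontal side is $t=i\pi/2+\mu(\sigma-i)$, $|\sigma|\leq\mu^{-\kappa}$. On it $w=-\frac\mu2(\sigma-i)(1+O(\mu^c))$, and the angles are $(\theta,\ph+\sigma\mu\Omega)+O(\mu^c)$. Since $\kappa$ is small, these errors and the terms $k\neq k_i$ contribute $o(\mu^{1+2a_i})$.

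The maps $\Psi^{\pm1}$ are applied at points where $|w|\asymp T$. They change $\xi_i\cdot I$ only through terms of the generator which have a factor with $\xi_i\cdot l_f(k)\neq0$. So they contribute $O(\mu T^{2a_i})=o(\mu^{1+2a_i})$. Finally, by Hankel's formula,
\[ \Big|\int_\R(\sigma-i)^{2a_i}e^{i\lambda\sigma}d\sigma\Big|=\frac{2\pi\lambda^{-2a_i-1}e^{-\lambda}}{\Gamma(-2a_i)}\neq0\qquad(\lambda>0), \]
and this applies to $\lambda=l_f(k_i)\cdot\omega^*$ by \eqref{cone}. We obtain
\[ \xi_i\cdot(K_{i(T-\mu)}-\id)_I=\mu^{1+2a_i}\big(\gamma_ie^{il(k_i)\cdot\psi}+o(1)\big),\qquad|\gamma_i|\asymp1 . \]
Write $\xi=\sum x_i\xi_i$ and choose $i$ which maximizes $|x_i|\mu^{1+2a_i}$. Then the mode $l_f(k_i)$ of $\xi\cdot(K_{i(T-\mu)}-\id)_I$ has size $\gtrsim\mu$. By \eqref{decay} it still has polynomial size at $\zeta_0$.
\end{proof}

\section{A lower bound for the splitting}\label{ssplit}

\para To see exponentially small effects we need better coordinates near the saddle. The \emph{box} of a good point $J_0$ is the domain $|J-J_0|,|u|,|v|\leq4r$, $|\Im\psi|\leq C_0/2$.

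\begin{lemma}\label{box}
On each box there are exact symplectic real-analytic coordinates, $\Oi$-close to the Birkhoff chart, in which $H\circ\Psi$ is the sum of a function $g(J,N)=g_0+\Oi$ and of a negligible remainder.
\end{lemma}

\begin{proof}
On a domain twice as large, the Hamiltonian is $g_0+f$ with $f=\Oi$. For $|l|\leq\mu^{-3}$ and $(l,j)\neq0$, the divisor $il\cdot\partial_Jg_0+j\partial_Ng_0$ has modulus at least $\mu^{m_0}/2$. This follows from \eqref{good} if $j=0$, and from the size of its real part if $j\neq0$. These bounds survive a change $\Oi$ of $g_0$.

We perform $CL$ Newton steps. Each one adds the average of $f$ to the integrable part, removes the other modes with $|l|\leq\mu^{-3}$, and uses a fraction $\asymp1/L$ of the domain. It replaces $|f|$ by at most $\mu^{-C}(|f|^2+\exp(-\mu^{-3}/CL))$. The final remainder is negligible.
\end{proof}

\para Let $J$ be real, within $r/2$ of a good point, and take $\Omega=\partial_Ig(J,0)$. We now read the points $z(b,s,\ph)$ in the coordinates of Lemma~\ref{box}. For $\tau$ in the rectangle
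\[ \mathcal R=\{|\Re\tau|\leq1/2,\ -1/2\leq\Im\tau\leq\pi/2-C_2\mu L\}, \]
let $z(b,s,\ph,\tau)$ be the image of $z(b,s,\ph)$ under the time $\tau$ flow of $g-\Omega\cdot I$. All these points lie on the Lagrangian manifold $\{J=\mathrm{const},\ v=0\}$.

We call $b_0$ \emph{admissible} if $b_*/2\leq|b_0|\leq b_*$ and $J_t(b_0)$ is good for all $t\in\mathcal T$. By Lemma~\ref{twobump}(ii), the second condition excludes a set of measure $O(\mu^2L)$. So there are admissible values of both signs. Given $t\in\mathcal T$ and an admissible $b_0$, let $t_3=O(L)$ be the time at which the orbit of Lemma~\ref{twobump} reaches $v=r/4$ near $x=4\pi$. A \emph{transition} is the map $\Phi^{t_3}$, from our box to the box of $J_t(b_0)$. The coordinates of the image are denoted by $(\psi^+,J^+,u^+,v^+)$.

There is a polynomial $\rho_0>0$ such that the transition is defined at $z(b,s,\ph,\tau)$ for
\[ |b-b_0|\leq\rho_0,\quad|s-s_t(b)|\leq\rho_0,\quad|\Im\ph|\leq1,\quad\tau\in\mathcal R . \]
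Indeed, for $\Im\tau\leq\pi/2-T$ it differs from the averaged flow by $\Oi$, by \eqref{compare}. For larger $\Im\tau$ one has to insert a kick in each of the two excursions. By Lemma~\ref{kick}(i) the difference is then $O(\mu^{C_1-C})$, with $C$ independent of $C_1$. We fix $C_1$ large, and with it $C_2$.

By Lemma~\ref{twobump} and Rouch\'e's theorem, the equation $u^+=0$ determines $s$ holomorphically. We define
\[ Y(b,\ph,\tau)=I^+-I \]
at this solution. It is bounded by $1$, and it is $\Oi$ for $\Im\tau\leq1$. By Lemma~\ref{box}, for real arguments,
\begin{equation}\label{invariance}
Y(b,\ph+\tau\Omega,\tau)-Y(b,\ph,0)\quad\text{is negligible.}
\end{equation}

The next proposition is the core of the paper.

\begin{proposition}\label{split}
There is $C$ with the following property. For every $J$ as above, every unit vector $\xi\in\R^d$ and either sign, there are $t\in\mathcal T$, an admissible $b_0$ of this sign and real $b,\ph$, with $|b-b_0|\leq\rho_0/2$, such that
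\[ |\xi\cdot Y(b,\ph,0)|\geq\exp(-C/\mu). \]
\end{proposition}

\begin{proof}
Suppose not. Along a subsequence we can then choose $J$, $\xi$ and an admissible $b_0$ such that $|\xi\cdot Y(b,\ph,0)|\leq\exp(-C'/\mu)$ for all $t\in\mathcal T$ and all such $b,\ph$, where $C'\to\infty$. We may assume that $C'$ grows slowly.

\smallskip\emph{Step 1: continuation towards the singularity.} By \eqref{invariance}, the same bound holds, up to a factor $2$, for all real $\tau\in\mathcal R$. Let $\tau_0=t_*+\zeta_0=i(\pi/2-2C_2\mu L)$. In the upper part of $\mathcal R$, the harmonic measure of the real side seen from $\tau_0$ is $\gtrsim\mu L$. The two constants theorem gives
\begin{equation}\label{small}
\xi\cdot Y(b,\ph,\tau_0)=\Oi .
\end{equation}

\smallskip\emph{Step 2: the phase of the second kick as a free variable.} Fix $t\in\mathcal T$ and put
\[ M(b,s,\ph,\alpha)=G^{t_3-t_1-t_2(b)-t_*}\,(R_{-\alpha}KR_\alpha)\,G^{t_2(b)}\,K\,G^{t_1+t_*}z(b,s,\ph), \]
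where the second kick is carried to the second excursion by the deck transformation. At times $t_1$ and $t_1+t_2(b)$, the averaged orbit satisfies the hypothesis made at the beginning of Section~\ref{ssing}. So both kicks are applied well inside $\mathcal U$. Hence $M$ is holomorphic for $b$ in a \emph{fixed} disc around $b_0$, $|s-s_t(b)|\leq\rho_0$ and $|\Im\alpha|\leq\kappa L/4$.

We solve $u=0$ for $s$ at the point $M$, in the Birkhoff chart, and we call $F(b,\ph,\alpha)$ the resulting change of $\xi\cdot I$. Then $|F|\leq1$. For real $b$ near $b_0$, the definition of the kick, \eqref{compare} and Lemma~\ref{kick}(ii) give
\[ \Phi^{t_3}z(b,s,\ph,\tau_0)=R_{(t_3-t_1)\Omega}\,G^{\tau_0}M\big(b,s,\ph+t_1\Omega,t_2(b)\Omega\big)+\Oi . \]
Near the saddle, the two outer maps preserve $I$ and $\{u=0\}$ up to $\Oi$. So \eqref{small} becomes
\begin{equation}\label{smallF}
F\big(b,\ph,t_2(b)\Omega\big)=\Oi\qquad\text{for real }b,\ph,\quad|b-b_0|\leq\rho_0/2 .
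\end{equation}

\smallskip\emph{Step 3: removal of the second kick.} Fix a real $\ph$ and expand
\[ F(b_0+\mu\lambda,\ph,\alpha)=\sum_{j\geq0,\ l\in\Z^d}F_{jl}\lambda^je^{il\cdot\alpha},\qquad|F_{jl}|\leq(C\mu)^j\mu^{\kappa|l|/4}. \]
We claim that $m=\max|F_{jl}|$ is $\Oi$, uniformly in $t$ and $\ph$. Otherwise $m\geq\mu^C$ along a subsequence, for some choice of $t$ and $\ph$. Only finitely many terms are then comparable with $m$. After a further extraction, the functions
\[ \lambda\longmapsto m^{-1}F\big(b_0+\mu\lambda,\ph,t_2(b_0+\mu\lambda)\Omega\big) \]
converge uniformly on the unit disc to a finite sum
\[ \sum c_{jl}\lambda^je^{i\varsigma(l\cdot\omega^*)\lambda},\qquad\max|c_{jl}|=1, \]
where $\varsigma=\lim t_2'(b_0)\neq0$ by Lemma~\ref{twobump}(i). The numbers $l\cdot\omega^*$ are distinct, so this sum is not identically zero. On the other hand our functions are bounded, and by \eqref{smallF} they are $\Oi$ on a real interval of polynomial length around $0$. So each of their derivatives at $0$ tends to zero. This contradiction proves the claim.

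In particular the mean of $F(b_0,\ph,\cdot)$ is $\Oi$. Now $K-\id$ has only modes with $l\cdot\omega^*>0$. So $F$ remains holomorphic when $\alpha$ is replaced by $\alpha+i\sigma\omega^*$, $\sigma\geq0$, and its mean does not change. As $\sigma\to\infty$, the second kick tends to the identity. The mean is therefore equal to $\chi(\hat s_t(\ph),\ph)$, where
\[ \chi(s,\ph)=\xi\cdot(K-\id)_I\big(G^{t_1+t_*}z(b_0,s,\ph)\big) \]
and $\hat s_t(\ph)=s_t(b_0)+O(\mu^3)$ solves $u=0$ in the absence of the second kick.

\smallskip\emph{Step 4: conclusion.} The function $\chi(\cdot,\ph)$ does not depend on $t$. It is holomorphic and bounded by $1$ on a fixed disc around $s_1(b_0)$, and it is $\Oi$ at all the points $\hat s_t(\ph)$, $t\in\mathcal T$. By Lemma~\ref{twobump}(iii), these points have mutual distances $\gtrsim\mu^2$, and they lie within $O(\mu)$ of a real point $\hat s$ independent of $\ph$. Their number tends to infinity. Lagrange interpolation at $j$ of them gives $\chi(\hat s,\ph)=O(\mu^j)$, for every $j$ and uniformly in $\ph$. Since $G$ commutes with the translations $R_\alpha$, this contradicts Lemma~\ref{kick}(iii).
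\end{proof}

\section{The drifting orbits}\label{sdrift}

\para The jump $Y$ may be much larger in some directions than the bound of Proposition~\ref{split}. If we measured the progress towards a target with the Euclidean distance, the quadratic term could cancel the gain. We use instead a norm adapted to the Fourier modes.

Let $Q=\mu^{-2}$ and $n_Q(\zeta)=Q^{-d-1}\sum_{|l|\leq Q}|l\cdot\zeta|$ for $\zeta\in\R^d$. Let $\mathcal V$ be the set of vertices of the polytope $\{n_Q\leq1\}$, and let $\|I\|=\max_{\zeta\in\mathcal V}\zeta\cdot I$ be the dual norm. Both norms are uniformly equivalent to $|\cdot|$. A vertex is annihilated by $d-1$ independent vectors $l$. So $\mathcal V$ has polynomially many elements and, by Cramer's rule, a non-zero product $l\cdot\zeta$, $\zeta\in\mathcal V$, has modulus $\gtrsim Q^{1-d}$. Given a target $I_*$, we set
\[ \mathcal L(I)=\frac1{Q'}\log\sum_{\zeta\in\mathcal V}e^{Q'\zeta\cdot(I-I_*)}=\|I-I_*\|+O(\mu^4),\qquad Q'=Q^{2d+4}. \]
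For a transition, we denote by $\mathcal Z$ the real manifold of image points with $u^+=0$. It is parametrized by $(b,\ph,\tau)$.

\begin{lemma}\label{lyap}
There are $C$ and a polynomial $\rho_1>0$ with the following property. Let $J=(P,I)$ be real and within $r/2$ of a good point, with $\|I-I_*\|\geq\mu^3$. For either sign of $b_0$, there are a transition and a ball of radius $\rho_1$ in $\mathcal Z$ on which
\[ \mathcal L(I^+)\leq\mathcal L(I)-\exp(-C/\mu). \]
\end{lemma}

\begin{proof}
Let $\pi_\zeta$ be the probability weights proportional to $e^{Q'\zeta\cdot(I-I_*)}$. Call $\zeta$ \emph{active} if $\zeta\cdot(I-I_*)\geq(1-Q^{-2d-1})\|I-I_*\|$. The other vertices have negligible total weight. If $\zeta,\zeta'$ are active, then
\[ n_Q(\zeta)+n_Q(\zeta')-n_Q(\zeta+\zeta')\leq2Q^{-2d-1}. \]
If $l\cdot\zeta$ and $l\cdot\zeta'$ had opposite signs for some $|l|\leq Q$, the left-hand side would be $\gtrsim Q^{-2d}$. So they do not, and the vector $\xi=\sum_{\rm active}\pi_\zeta\zeta$ satisfies
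\begin{equation}\label{signs}
|\xi|\asymp1,\qquad\pi_\zeta|l\cdot\zeta|\leq|l\cdot\xi|\quad(\zeta\text{ active},\ |l|\leq Q).
\end{equation}

Apply Proposition~\ref{split} to $\xi/|\xi|$. For the averaged flow, $\theta^+=\mathrm{const}+b\eta+(s_t(b)+\tau)\nu+o(1)$ on a fixed complex domain, and $\ph^+-\ph$ does not depend on $\ph$. So we may use $(\theta^+,\ph^+)\in\Sigma\times\T^d$ as coordinates on $\mathcal Z$, where $\Sigma$ is a square of side $\asymp\rho_0$ centred at the point given by the proposition. The manifold $\mathcal Z$ is isotropic and lies in $\{u^+=0\}$, so $J^+\cdot d\psi^+$ is closed on it. All our maps are exact, so its periods along the fast circles are $2\pi I$. Hence
\[ Y=\partial_{\ph^+}\mathcal S(\theta^+,\ph^+) \]
for a single-valued function $\mathcal S$. Thus $Y$ has zero mean in $\ph^+$, and its $l$-th Fourier coefficient is parallel to $l$.

By holomorphy, $Y$ agrees up to a negligible error with a polynomial of degree $Q$ in $\theta^+$ and $e^{\pm i\ph^+}$. Let $m$ be the maximum of $|\xi\cdot Y|$ on $\Sigma\times\T^d$, so that $m\gtrsim\exp(-C/\mu)$. Comparing Fourier coefficients by means of \eqref{signs}, we get $\pi_\zeta|\zeta\cdot Y|\leq\mu^{-C}m$ for active $\zeta$. Since $Y=\Oi$,
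\[ e^{Q'(\mathcal L(I+Y)-\mathcal L(I))}=\sum_\zeta\pi_\zeta e^{Q'\zeta\cdot Y}=1+Q'\,\xi\cdot Y+m\,\Oi . \]
By the inequalities of Markov and Bernstein, $\xi\cdot Y$ is $\mu^{-C}m$-Lipschitz on $\Sigma\times\T^d$. It has zero mean on the torus $\theta^+=\mathrm{const}$ where $m$ is attained. So it is at most $-\mu^Cm$ at some point, and at most half of this value on a ball of polynomial radius.
\end{proof}

\para It remains to link the transitions. Fix an energy $E$, a polynomial $\rho>0$ much smaller than $\rho_1$, and then a large exponent $m_1$. A \emph{window} is a real-analytic map $(\lambda,u)\mapsto(\psi,J,u,v)$ into the box of a good point $J_0$, holomorphic for $|\lambda|,|u|\leq\rho$, on which
\[ |J-J_0|\leq r/4,\quad|v|\leq r/2,\quad|\Im\psi|\leq1,\quad|H\circ\Psi-E|\leq\mu^{m_1}, \]
and such that
\[ |I(\lambda,0)-I(0,0)|\leq\mu^{m_1},\qquad|\partial_\lambda J(\lambda,0)|\geq\mu^3 . \]
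Its \emph{core} is the real arc $\lambda\mapsto J(\lambda,0)$. Its \emph{height} is the maximum of $\mathcal L(I)$ on the core.

\begin{lemma}\label{step}
Let a window be given, with $\|I-I_*\|\geq\mu^3$ on its core. Its image under the flow, at some time at most $\exp(C/\mu)$, contains a window whose height is smaller by at least $\exp(-C/\mu)$. From the first core to the second, $I$ changes by $O(\mu^{m_1})$, and $P$ moves along the slow curve by a distance $\asymp\mu^2$ in a direction which can be prescribed. The real points of the second window come from real points of the first, along orbits on which $y$ and the variation of $J$ are bounded.
\end{lemma}

\begin{proof}
\emph{Choice of a point of the core.} Let $\varpi(\lambda)=\partial_Jg(J(\lambda,0),0)$. The part $|\lambda|\leq\rho/2$ of the core lies within $O(\mu^{m_1})$ of an arc of a slow curve. By Cauchy's estimates it is almost tangent to this arc, whose length is therefore $\gtrsim\rho\mu^3$. If $m_1$ is large, Lemma~\ref{twist} provides a real $\lambda_0$, $|\lambda_0|\leq\rho/2$, such that
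\[ |l\cdot\varpi(\lambda_0)|\geq\mu^C,\qquad0<|l|\leq\rho^{-2}. \]
The linear flow of frequency $\varpi(\lambda_0)$ is then $\rho$-dense in $\T^{n-1}$ in polynomial time. To see this, average along it a smooth bump function of width $\rho$, whose Fourier tail beyond $\rho^{-2}$ is $\Oi$.

Apply Lemma~\ref{lyap} to $J=J(\lambda_0,0)$, with the sign which gives the prescribed direction in Lemma~\ref{twobump}(ii). The centre of the ball is the image of a point $(\psi^\dagger,J,u^\dagger,0)$ under the transition. Given a large constant $C_3$, we choose $t\in[e^{C_3/\mu},2e^{C_3/\mu}]$ such that $\hat\psi=\psi(\lambda_0,0)+t\varpi(\lambda_0)$ lies within $\rho$ of $\psi^\dagger$.

\smallskip\emph{Passage near the saddle.} We restrict the window to
\[ \lambda=\lambda_0+\frac{\lambda'}{t\,|\varpi'(\lambda_0)|},\qquad|\lambda'|\leq1, \]
and we claim that its time $t$ image contains a holomorphic surface
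\begin{equation}\label{surface}
(\lambda',u')\longmapsto\Big(\hat\psi+\lambda'\frac{\varpi'(\lambda_0)}{|\varpi'(\lambda_0)|},\,J,\,u',\,0\Big)+O(\mu^{-C}/t),\qquad|u'|\leq r/2 .
\end{equation}
In the box, up to negligible terms,
\[ \dot u=u\,\partial_Ng,\quad\dot v=-v\,\partial_Ng,\quad\dot J=0,\quad\dot\psi=\partial_Jg,\qquad\partial_Ng=1+o(1). \]
Cut $[0,t]$ into steps of length close to $1$. By Rouch\'e's theorem, the image under one step of a holomorphic graph over $|u|\leq\varrho$ contains a holomorphic graph over $|u|\leq\min(2\varrho,r/2)$, which depends holomorphically on $\lambda'$.

On an orbit which stays in the box during $[0,t']$ one has, up to negligible terms, $|u(s)|\lesssim re^{-(t'-s)/2}$ and $|v(s)|\leq re^{-s/2}$, and $J$ is constant. So $\psi(t')-\psi(0)$ differs from $t'\varpi(\lambda)$ by $O(t'\min(r,\mu^{-C}e^{-t'/2}))$ plus a negligible term. In particular $\Im\psi$ remains bounded, and the induction goes on until time $t$. The same estimates at $t'=t$ give \eqref{surface}.

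\smallskip\emph{The new window.} We apply the transition to \eqref{surface}. We have $\varpi'=(B+o(1))\partial_\lambda J$, and $\partial_\lambda J$ is almost of the form $(P',0)$ with $\nu\cdot P'=0$. So the slow part of $\varpi'/|\varpi'|$ is uniformly transverse to $\nu$. In the coordinates $(b,s,\ph,\tau)$, this means that $|\partial b/\partial\lambda'|\asymp1$. Changing $u'$ at fixed $\psi$ changes $\tau$, and changes $s$ by an almost opposite amount. So, by Lemma~\ref{twobump}, $u^+$ vanishes for some $u'$ close to $u^\dagger$, and $|\partial u^+/\partial u'|$ has a polynomial lower bound there.

If $\rho$ is a high enough power of $\mu$, we can therefore parametrize the image by $(\lambda',u^+)$, with $|\lambda'|,|u^+|\leq\rho$. The constraints on $\rho$ involve only $r$, $\rho_0$ and $\rho_1$. Along $u^+=0$ we have $I^+=I+\Oi$ and $J^+=J_{t_0}(b)+\Oi$, where $t_0\in\mathcal T$ is the label of the transition. Hence $|\partial_{\lambda'}J^+|\asymp\mu^2$. The energy is conserved, so we have obtained a window.

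Its real points with $u^+=0$ lie within $O(\mu^{-C}/t)$ of the ball of Lemma~\ref{lyap}. For large $C_3$, this error is much smaller than the decrease of $\mathcal L$. The solutions given by Rouch\'e's theorem are unique, so real points come from real points.
\end{proof}

\para We can now conclude.

\begin{proof}[Proof of Theorem~\ref{main}]
In the rescaled variables, $\gamma$ is a path $I_\gamma$ of length $O(1/\mu)$ in a level set of $h$. We place on it $O(\mu^{-3})$ successive targets, from one end to the other, at distances at most $\mu^2$. Let $J^0$ be the point with $I=I_\gamma(0)$ and $\nu=\nu^*$, and let $E=g_0(J^0,0)$. The slow curve of $J^0$ contains a good point within $O(\mu^4)$ of $J^0$. If $J(\lambda)$ is its parametrization by arc length from that point, then $(\lambda,u)\mapsto(0,J(\lambda),u,0)$ is a window.

We apply Lemma~\ref{step} repeatedly, and we pass to the next target as soon as the core contains a point with $\|I-I_*\|<\mu^3$. For each target the height starts at $O(\mu^2)$ and decreases at every step. So $I$ stays within $O(\mu^2)$ of the current target, which is reached after at most $\exp(C/\mu)$ steps.

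We must check that the cores stay in $\mathcal N$. This is clear for $\omega$. Since $h(I)=h(I_\gamma(0))+O(\mu)$, the conservation of energy gives
\[ \nu\cdot B_s^{-1}\nu=\nu^*\cdot B_s^{-1}\nu^*+O(\mu). \]
Each step moves $\nu$ along its ellipse by a distance $\asymp\mu^2$, and we always choose the direction which leads towards the ray $\R_+\nu^*$. Hence $\nu=\nu^*+O(\mu)$ throughout.

Take a real point of the last window and follow it back to the first. Along this orbit $y$ and $\nu$ are bounded, and $I$ stays at a bounded distance from the current target. On the real domain, $\Psi$ changes the actions by $O(\mu)$. So the original actions $\mu p$ follow $\gamma$ within $O(\mu)$, and the total time is at most $\exp(C/\mu)$. As $\mu=\sqrt\eps$, the theorem is proved.
\end{proof}

\end{document}
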